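\documentclass[a4paper,12pt]{amsart}
\usepackage[cm]{fullpage}
\usepackage{amssymb}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}

\newcommand{\bC}{\mathbb{C}}
\newcommand{\bR}{\mathbb{R}}
\newcommand{\bZ}{\mathbb{Z}}
\newcommand{\bfk}{\mathbf{k}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\ii}{\mathbf{i}}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Res}{Res}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\title{Stability conditions on Fukaya categories of Milnor fibers}
\author{Claude}
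\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Consider a weighted homogeneous isolated hypersurface singularity of dimension at least two which is not of Calabi--Yau type. We prove that the compact Fukaya category of its Milnor fiber has a Bridgeland stability condition if and only if the singularity is rational. In the rational case, the periods of the holomorphic volume form on every smoothing by lower order terms form the central charge of a stability condition. In the non-rational case, there is no bounded t-structure.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{}
For $n\ge2$, let $f\in\bC[x_0,\ldots,x_n]$ be a weighted homogeneous polynomial with an isolated critical point at the origin. Write $d_0,\ldots,d_n$ for its positive integer weights and $h$ for its degree, and set
\[
a=d_0+\cdots+d_n-h.
\]
The singularity is rational if and only if $a>0$ \cite{Fle}, and is of \emph{Calabi--Yau type} if $a=0$. Let $U$ be the space of polynomials of weighted degree less than $h$. For $u\in U$, set
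\[
V_u=\{f+u=0\}\subset\bC^{n+1},\qquad
\Omega_u=\Res\frac{dx_0\wedge\cdots\wedge dx_n}{f+u}.
\]
Outside the discriminant $\Delta\subset U$, the variety $V_u$ is smooth, and is a model of the Milnor fiber of $f$.

\subsection{}
Let $\cF(V_u)$ be the derived Fukaya category of closed exact Lagrangian branes, graded by $\Omega_u$, over a field $\bfk$ of characteristic zero. As in \cite{Joy}, the shift $[1]$ raises phases by one. With the opposite convention of \cite{Sei08}, all central charges below should be conjugated.

\subsection{}
Lekili and Ueda \cite{LU} show that for double suspensions of Brieskorn--Pham polynomials, the quotient $\cW(V_u)/\cF(V_u)$ of the wrapped Fukaya category is a cluster category. In their main example $x^k+y^{m-k}+z^2+w^2$, the category $\cF(V_u)$ consists of finite-dimensional modules over a Ginzburg algebra. Its bounded t-structures and their tilts underlie the cluster combinatorics.

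One would like to know which singularities have such t-structures, and whether they come from the complex geometry of $V_u$. The general conjecture \cite{Bri07,Joy} is that a holomorphic volume form defines a stability condition on the Fukaya category. For Milnor fibers, string theory singles out the inequality $a>0$ \cite{GVW,SV}. We prove the conjecture under this inequality, and show that it fails when $a<0$.

\begin{theorem}\label{th:main}
Assume $a>0$. For every $u\in U\setminus\Delta$, there is a stability condition $\sigma_u$ on $\cF(V_u)$ with central charge
\[
Z_u(E)=\int_{[E]}\Omega_u,
\]
which has the support property with respect to $H_n(V_u;\bZ)$. Under parallel transport, $\sigma_u$ depends continuously on $u$. In particular, the period map lifts to a monodromy-equivariant holomorphic map from the universal cover of $U\setminus\Delta$ to the space of stability conditions.
\end{theorem}

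\begin{theorem}\label{th:converse}
If $a<0$, then neither $\cF(V_u)$ nor its idempotent completion has a bounded t-structure.
\end{theorem}

\begin{corollary}
If $f$ is not of Calabi--Yau type, then the following are equivalent:
\begin{enumerate}
\item The singularity defined by $f$ is rational.
\item The compact Fukaya category of its Milnor fiber has a bounded t-structure.
\item The compact Fukaya category of its Milnor fiber has a stability condition.
\end{enumerate}
\end{corollary}

\subsection{}
The polynomial $f$ need not be invertible or a suspension, and the proofs use no mirror symmetry. Theorem \ref{th:main} applies, for example, to every smooth hypersurface of degree $2\le h\le n$ in $\bC^{n+1}$ which is transverse to the hyperplane at infinity. For $n=3$, it covers the Seiberg--Witten geometries attached to canonical hypersurface singularities by Shapere and Vafa \cite{SV}.

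It also has a consequence for the quotient studied in \cite{LU}. We take $\cW(V_u)$ to be idempotent-complete.

\begin{corollary}
If $a>0$, then $\cF(V_u)$ and the Verdier quotient $\cW(V_u)/\cF(V_u)$ are idempotent-complete.
\end{corollary}

\begin{proof}
A category with a bounded t-structure is idempotent-complete \cite{LC} and has $K_{-1}=0$ \cite{AGH}. Hence $K_0(\cW(V_u))$ surjects onto $K_0$ of the idempotent completion of the quotient, and Thomason's classification of dense subcategories \cite{Thm} applies.
\end{proof}

\subsection{}
Periods have been lifted to stability conditions for Kleinian singularities \cite{Tho,Bri09}, for singularities of type $A$ in all dimensions \cite{BQS,Ike}, for threefolds associated with quadratic differentials \cite{BS,Smi}, and for flat surfaces \cite{HKK}. These results rest on root systems or on curves in a surface. Ikeda and Qiu \cite{IQ} induce stability conditions on Calabi--Yau completions from those of small global dimension. For recent work in higher dimensions, see \cite{Fan} on products, \cite{ALT} on Gepner points on the mirror side, and \cite{HKKP} for a conjectural framework. Theorem \ref{th:converse} is a symplectic counterpart of Neeman's theorem on perfect complexes over singular schemes \cite{Nee}. The mirror equivalences of \cite{LU22} link the two statements in special cases.

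\subsection{}
We do not treat $a=0$ or singularities which are not weighted homogeneous. We do not prove that stable objects have special Lagrangian representatives, or that the hearts obtained have finite length.

\subsection{}
The sections are arranged in the following way.

\subsubsection{}
Section \ref{sc:LG} embeds $\cF(V_u)$ into the Fukaya--Seidel category $\cD$ of an auxiliary function $W$ on $V_u$. Theorem \ref{th:converse} is proved in Section \ref{sc:converse}.

\subsubsection{}
Section \ref{sc:max} gives maximum principles and a Hartogs theorem for families of stability conditions.

\subsubsection{}
Sections \ref{sc:models} and \ref{sc:gluing} construct stability conditions on $\cD$ with central charge $\int e^{-W}\Omega_u$ when $W$ is large. The relation between exponential central charges and semiorthogonal decompositions comes from \cite{HL,HJR}; see also \cite{KRZ}.

\subsubsection{}
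Section \ref{sc:proof} extends these stability conditions by the Hartogs theorem and lets $W$ tend to zero. If $a>0$, then objects of $\cF(V_u)$ keep bounded mass while all other objects become infinitely heavy, and this gives Theorem \ref{th:main}. Limits with such a separation of masses are studied in \cite{BPPW,HJR}.

\section{Landau--Ginzburg models on Milnor fibers}\label{sc:LG}

\subsection{}
Fix a common multiple $d>3\max_i d_i$ of the weights. By Bertini's theorem and Euler's identity, a general weighted homogeneous polynomial of degree $d$ or $2d$ has no critical point on $V_0\setminus\{0\}$. Fix such a polynomial $q$ of degree $2d$.

Let $P$ be the space of pairs $p=(u,W)$, where $u\in U$ and $W-q$ has weighted degree less than $2d$. It is a vector space with origin $(0,q)$. We also write $\Delta$ for the preimage of the discriminant in $P$. The group $\bC^\times$ acts on $P$ with positive weights by
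\[
(t\cdot u)(x)=t^hu(t^{-1}\cdot x),\qquad (t\cdot W)(x)=t^{2d}W(t^{-1}\cdot x),
\]
and the weighted dilation $x\mapsto t\cdot x$ gives
\begin{equation}\label{eq:scaling}
(V_{t\cdot u},\,t\cdot W,\,\Omega_{t\cdot u})\cong(V_u,\,t^{2d}W,\,t^a\Omega_u).
\end{equation}
Thus every member of the family is a rescaling of a small deformation of the isolated complete intersection singularity $(f,q)$. In particular, no critical point escapes to infinity.

\subsection{}
We call $p$ \emph{good} if the following hold:
\begin{itemize}
\item $V_u$ has at worst nodes.
\item At each node, $dW\ne0$ and the Hessian of $f+u$ is non-degenerate on $\ker dW$.
\item On the smooth locus of $V_u$, the critical points of $W$ are of type $A_1$ or $A_2$.
\end{itemize}

\begin{lemma}\label{lm:good}
The discriminant is a hypersurface. The points which are not good lie in a $\bC^\times$-invariant algebraic subset of codimension at least two.
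\end{lemma}

\begin{proof}
The space $U$ contains all affine linear functions. Hence the variety of pairs $(x,u)$, with $x$ a singular point of $V_u$, is irreducible of dimension $\dim U-1$. It is finite over $U$. Its general point is a node, since a general linear perturbation of $f$ is Morse. This proves the first assertion and deals with the first condition.

The functions $W$ realize all $3$-jets at each point. So for each $u$, the second condition fails in codimension at least one, and the third in codimension at least two. The second can fail only over $\Delta$.
\end{proof}

\subsection{}
For $p\notin\Delta$, let $\cD_p$ be the derived Fukaya--Seidel category of $W\colon V_u\to\bC$, with reference fiber over a large positive number. We often write $\cD$ and $\cF$ for $\cD_p$ and $\cF(V_u)$.

The \emph{thimble in direction $\theta\in(-\pi,\pi)$} from a critical value $c$ lies over the ray $c+e^{\ii\theta}\bR_{\ge0}$, which is turned far away to the positive real direction. Thimbles in direction $0$ are called \emph{horizontal}. We use the following results from Picard--Lefschetz theory \cite[Sections 17--18]{Sei08}, \cite{Sei09,GPS}.

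\begin{itemize}
\item[(F1)] The categories $\cD_p$ form a local system on $P\setminus\Delta$. A distinguished basis of thimbles is a full exceptional collection, and $K(\cD_p)=H_n(V_u,\{\Re W\gg0\})$. Morphisms in the collection are given by the Floer cohomology of vanishing cycles. In our convention, they go from upper to lower rays for horizontal thimbles, and from right to left for downward thimbles.

\item[(F2)] The thimbles from one critical point in directions $\theta$ and $\theta'$, with $|\theta-\theta'|<\pi$, are two vertices of an exact triangle. The third vertex is generated by the thimbles in direction $\theta$ from the critical values in the sector between the two rays. A matching sphere is the cone of the unit morphism between its two thimbles.

\item[(F3)] The category $\cF$ is a full subcategory of $\cD$, compatibly with parallel transport and homology classes. For $E$ in its idempotent completion $\cF^\pi$ and $X\in\cD$, one has $\Hom^i(E,X)\cong\Hom^{n-i}(X,E)^\vee$.
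\end{itemize}

Let $G=S_1\oplus\cdots\oplus S_\mu$ be the sum of a distinguished basis of vanishing spheres of $f$, transported to $V_u$. Let $\Phi$ be the $h$-th power of the ordered product of their spherical twists, which is an autoequivalence of $\cD$. Seidel's computation of the graded monodromy \cite[Section 4c]{Sei00}, together with \cite[Corollary 17.17]{Sei08}, gives:

\begin{itemize}
\item[(F4)] One has $\Phi E\cong E[-2a]$ for every closed exact Lagrangian brane $E$.
\end{itemize}

The central charge that we use on $\cD_p$ is
\[
Z_p(X)=\int_{[X]}e^{-W}\Omega_u .
\]
It is holomorphic in $p$. We fix an integer-valued norm $\|\cdot\|$ on $K(\cD)$, locally in $p$. This lattice contains $H_n(V_u;\bZ)$, since the fiber of $W$ is affine of dimension $n-1$.

\begin{lemma}\label{lm:amplitude}
Assume $a\ne0$. For $T\in\cD$ and $N>0$, there is $N'$ with the following property. If $E\in\cF^\pi$ and $\Hom^*(E,G)$ lies in degrees $[-N,N]$, then $\Hom^*(E,T)$ lies in degrees $[-N',N']$, and
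\[
\dim\Hom^*(E,T)\le N'\dim\Hom^*(E,G).
\]
\end{lemma}

\begin{proof}
There is a triangle $C\to T\to\Phi T$, where $C$ is an iterated extension of shifts of the $S_j$. By (F4), $\Phi^kC$ is an iterated extension of the same objects shifted by $[-2ak]$. Hence $\Hom^*(E,\Phi^kC)$ lies in degrees $2ak+[-N_1,N_1]$ and has dimension at most $N_1\dim\Hom^*(E,G)$, with $N_1$ independent of $E$ and $k$.

For fixed $E$ and $i$, (F4) also gives
\begin{equation}\label{eq:escape}
\Hom^i(E,\Phi^kT)=\Hom^i(\Phi^{-k}E,T)=0\qquad\text{for }|k|\gg0.
\end{equation}
The long exact sequences therefore bound $\dim\Hom^i(E,T)$ by each of
\[
\sum_{k\ge0}\dim\Hom^i(E,\Phi^kC),\qquad \sum_{k<0}\dim\Hom^{i+1}(E,\Phi^kC).
\]
One of these sums vanishes if $|i|>N_1+1$, and each has a bounded number of non-zero terms.
\end{proof}

\section{Non-rational singularities}\label{sc:converse}

\begin{proof}[Proof of Theorem \ref{th:converse}]
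Set $b=-2a>0$. Let $\cC$ be $\cF$ or $\cF^\pi$, and suppose that it has a bounded t-structure. Choose an exceptional object $T\in\cD$ with $\Hom^*(G,T)\ne0$. We will show that $T\in\cC$.

By (F3), the spaces $\Hom^*(Y,G)$ and $\Hom^*(G,Y)$ lie in a fixed range of degrees for all $Y$ in the heart. Lemma \ref{lm:amplitude} then gives $m$ such that
\begin{equation}\label{eq:lower}
\Hom(\cC^{<-m},T)=0.
\end{equation}
Let $T_k\in\cC$ be the fiber of $T\to\Phi^kT$. There are triangles $T_k\to T_{k+1}\to\Phi^kC$, and $\Phi^kC\in\cC^{\le N-kb}$ for some fixed $N$. Hence $T_k\in\cC^{\le N}$, and $H^i(T_k)\to H^i(T_l)$ is an isomorphism for $l\ge k$ and $i>N+1-kb$.

Set $R=\tau^{<-m}T_k$ and $X=\tau^{\ge-m}T_k$. By \eqref{eq:lower}, the map $R\to T_l$ factors through $\Phi^lT[-1]$. By \eqref{eq:escape}, it vanishes for $l\gg0$. It follows that $H^i(T_k)=0$ for $N+1-kb<i<-m$, so that $R\in\cC^{\le N+1-kb}$.

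By \eqref{eq:lower} again, $T_k\to T$ factors through $X$. Let $T'$ be the cone of $X\to T$. Since $X\in\cC^{[-m,N]}$, the space $\Hom^*(G,T')$ lies in a range of degrees independent of $k$. The triangle $R[1]\to\Phi^kT\to T'$ shows that it also lies in degrees at most $-kb+O(1)$. So it vanishes for large $k$.

Then $\Phi T'\cong T'$. By \eqref{eq:escape} applied to $T'$, and by (F3), the object $T'$ is orthogonal to $\cC$ on both sides. Thus $T\cong X\oplus T'$ with $X\ne0$. Since $T$ is exceptional, $T\cong X\in\cC$. Now (F3) gives $\Hom^n(T,T)\ne0$, a contradiction.
\end{proof}

\section{Maximum principles}\label{sc:max}

\subsection{}
All stability conditions are required to have the support property: $\|X\|\le C|Z(X)|$ for semistable $X$. We write $\cP$ for the slicing, $m(X)$ for the mass, and $\phi^\pm(X)$ for the largest and smallest phases. The \emph{stable factors} of $X$ are the Jordan--H\"older factors of its Harder--Narasimhan factors.

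We use three standard facts \cite{Bri07,Bay,BS}.
\begin{itemize}
\item The map to central charges is a local homeomorphism. It has a local inverse on a ball whose radius depends only on $C$.
\item The functions $\log m(X)$ and $\phi^\pm(X)$, for $X\ne0$, are equicontinuous.
\item Stability of an object is an open condition, and semistability is a closed one.
\end{itemize}

A \emph{size} is a non-zero, shift-invariant function $\delta$ from objects to $\bZ_{\ge0}$ which vanishes on the zero object and is subadditive on triangles. Set
\[
g_\delta=\log\sup_{X\ne0}\frac{\delta(X)}{m(X)}.
\]
The supremum may be taken over stable objects. By equicontinuity, if $g_\delta$ is finite at one point of a connected family, then it is finite and continuous on that family.

\begin{lemma}\label{lm:psh}
Consider a continuous family of stability conditions over a disk, with holomorphic central charge. Then $\log m(E)$, $\phi^+(E)$ and $-\phi^-(E)$ are subharmonic for every $E\ne0$. So is $g_\delta$ if it is finite.
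\end{lemma}

\begin{proof}
A continuous function is subharmonic if near each point it has a subharmonic minorant which agrees with it at that point.

Let $A_j$ be the Harder--Narasimhan factors of $E$ at the given point. Their phases remain separated nearby, so that $m(E)=\sum_jm(A_j)\ge\sum_j|Z(A_j)|$. The logarithm of the last sum is the required minorant. For $\phi^+(E)$, use the harmonic function $\phi(A)$, where $A$ is a stable subobject of the first factor with the same phase. The case of $-\phi^-(E)$ is dual.

For $g_\delta$, rescale locally so that all masses are at least $1$. For $\eta>0$, set
\[
g^\eta=\log\sup_{X\ne0}\frac{\delta(X)}{m(X)^{1+\eta}}.
\]
This function is continuous, and can again be computed on stable objects. Since $\delta/m$ is bounded, only objects of bounded mass matter. On these, $m$ and $\delta$ take finitely many values, so the supremum is attained by a stable object $A$. The harmonic minorant $\log\delta(A)-(1+\eta)\log|Z(A)|$ shows that $g^\eta$ is subharmonic. As $\eta\to0$, it increases to the continuous function $g_\delta$.
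\end{proof}

\subsection{}
Let $\cX$ be the space of pairs $(p,\sigma)$, where $p\in P\setminus\Delta$ and $\sigma$ is a stability condition on $\cD_p$ with central charge $Z_p$. It is Hausdorff, and $\cX\to P$ is a local homeomorphism. In particular, two continuous lifts to $\cX$ of a connected family agree if they agree at one point.

\begin{proposition}\label{pr:hartogs}
Let $K\subset B\subset P$ be domains such that $B$ is the envelope of holomorphy of $K$. Every continuous section of $\cX$ over $K\setminus\Delta$ extends to $B\setminus\Delta$. If $\delta$ is a size invariant under parallel transport and $g_\delta<C$ on the section, then $g_\delta<C$ on the extension.
\end{proposition}

\begin{proof}
We first verify the continuity principle for $\cX$. Let $D_s$, $s\in[0,1]$, be a continuous family of closed analytic disks in $P$. Suppose that the disks with $s<1$, together with all the boundary circles, are lifted continuously to $\cX$. By Hurwitz's theorem, $D_1$ avoids $\Delta$. Apply Lemma \ref{lm:psh} to $\delta=\|\cdot\|$. It bounds the support constant uniformly on the disks with $s<1$. The local inverses therefore have a uniform radius, and the lift extends to $D_1$. By Lemma \ref{lm:psh}, the same principle holds for the open subset $\{g_\delta<C\}$ in the statement.

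By the theorem of Oka and Docquier--Grauert \cite{DG}, a connected Riemann domain over a vector space which satisfies the continuity principle is Stein. The given section thus takes values in a Stein manifold, which we embed as a closed submanifold of an affine space.

A theorem of Grauert--Remmert and Dloussky \cite{GR,Dlo} says that for a hypersurface $\Delta$ in the envelope of holomorphy $B$ of $K$, every holomorphic function on $K\setminus\Delta$ extends to $B\setminus\Delta$. Apply it to the coordinates of the section. By the identity theorem, the extension takes values in the submanifold and is a section.
\end{proof}

\section{Local models}\label{sc:models}

\subsection{}
Near a good parameter, the family $(V_u,W)$ has one of the following normal forms at each critical point or node, up to adding a constant to $W$:
\begin{align*}
\text{Morse:}&\quad W=y_1^2+\cdots+y_n^2\ \text{ on }\bC^n,\\
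\text{Airy:}&\quad W=\tfrac13y_1^3-\beta y_1+y_2^2+\cdots+y_n^2\ \text{ on }\bC^n,\\
\text{nodal:}&\quad W=w\ \text{ on }\{y_1^2+\cdots+y_n^2=w^2-z^2\}.
\end{align*}
To obtain the last one, take $W$ as a coordinate, apply the Morse lemma with parameters in the other coordinates, and use Weierstrass preparation.

We give the models their standard volume forms, namely the residue form in the nodal case. Their parameter spaces are a point, $\{\beta\in\bC\}$ and $\{z^2\in\bC^\times\}$. Set $z=0$ in the Morse case and $z=\frac23\beta^{3/2}$ in the Airy case, so that the critical values are always $\pm z$. Let $\cK$ be the Fukaya--Seidel category of the model and $Z^{\mathrm{mod}}=\int e^{-W}\Omega$. In the nodal case, we trivialize $\cK$ over $\{\Re z\ge0,\ z\ne0\}$.

The \emph{geometric phase} of a graded thimble is its grading at the critical point minus $\pi^{-1}\Im W$ at that point. It is the phase predicted by Laplace's method.

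\begin{lemma}\label{lm:models}
Each model has a continuous family of stability conditions over its parameter space, with central charge $Z^{\mathrm{mod}}$ and the following properties.
\begin{enumerate}
\item Up to shift, the stable objects belong to a fixed list of at most four objects. These are thimbles, except for the vanishing sphere of the node.
\item If $|\Im z|$ is large, then the only stable objects are the shifts of the two horizontal thimbles. Their phases differ from their geometric phases by $o(1)$ as $|\Im z|\to\infty$.
\item If an object $A$ of the list is stable, then $\phi(A)$ and $\log|Z^{\mathrm{mod}}(A)|$ are $O(1+|z|)$, except that the mass of the vanishing sphere tends to zero with $z$.
\end{enumerate}
\end{lemma}

These rank two families are of the kind studied in \cite{BQS,HKK}. We give a direct proof, since we need their asymptotics.

\begin{proof}
The Morse case is trivial. In the other cases, take $0<\arg z<\pi$, and let $E_0$ and $E_1$ be the horizontal thimbles from $z$ and $-z$. We grade them so that $\Hom^*(E_0,E_1)$ is $\bfk$ in the Airy case and $H^*(S^{n-1})$ in the nodal case. Let $S$ be the cone of the morphism of degree zero. It is the third thimble in the Airy case, and the vanishing sphere in the nodal case.

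Set $(\nu,\nu')=(\frac13,0)$ in the Airy case and $\nu=\nu'=\frac{n-1}2$ in the nodal case. Up to a constant factor in $Z^{\mathrm{mod}}$, the integral representations of Bessel functions give
\[
Z^{\mathrm{mod}}(E_0)=z^\nu K_\nu(z),\qquad
r:=\frac{Z^{\mathrm{mod}}(E_1)}{Z^{\mathrm{mod}}(E_0)}
=e^{-\pi\ii\nu'}\frac{K_\nu(e^{-\pi\ii}z)}{K_\nu(z)}.
\]
We recall from \cite{Wat} that $K_\nu(e^{-\pi\ii}z)=e^{\pi\ii\nu}K_\nu(z)+\pi\ii I_\nu(z)$. The function $K_\nu$ has no zeros for $|\arg z|\le\pi/2$, and $K_{1/3}$ has none for $|\arg z|\le\pi$. Moreover, $K_\nu(z)\sim\sqrt{\pi/2z}\,e^{-z}$ for $|\arg z|\le\pi$. Continuing the principal branch of $\log r$ from $z=0$ along the positive imaginary axis, we obtain
\begin{equation}\label{eq:logr}
\log r=2z+\pi\ii(\tfrac12-\nu')+o(1).
\end{equation}
Up to $o(1)$, its imaginary part is $\pi$ times the difference of the geometric phases. This is read off from the steepest descent contours in the Airy case, and from the form $e^{-w}(w^2-z^2)^{\nu-1/2}dw$ in the nodal case. We give $E_0$ the phase $\pi^{-1}\Im\log(z^\nu K_\nu(z))$.

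For each value of $\log r$ with positive imaginary part, there is a unique stability condition in which $E_0$ and $E_1$ are stable with phase difference $\pi^{-1}\Im\log r$ \cite{Mac}. Call this family chart A. The object $S$ is stable in chart A when $\Im\log r<\pi$, and there are no further stable objects up to shift.

\emph{The Airy case.} On the sector $0\le\arg z\le\pi$, the function $\Im\log r$ is harmonic. It lies in $[\pi/3,\pi/2]$ on the boundary, and is positive near infinity by \eqref{eq:logr}. So the sector lifts to chart A. The $\beta$-plane consists of three such sectors. On their common edges all three thimbles are stable, with the same phases from both sides, so the lifts glue.

\emph{The nodal case.} The spaces $\Hom^*(S,E_0)$ and $\Hom^*(E_0,S)$ are one-dimensional, in degrees $1$ and $n-1$. For $0\le j\le n-2$, the objects $E_0$ and $S[j]$ are therefore the simple objects of a heart, and consecutive hearts differ by a simple tilt. They give a family, chart B, over
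\[
-(n-1)\pi<\Im\log(r-1)<\pi,
\]
in which $E_0$ and $S$ are stable. These hearts are uniserial, so their stable objects have length at most two. Those of length two are $E_1$ and the thimble $E_{-1}$ from $-z$ passing on the other side of $z$. Charts A and B agree over the half plane $0<\arg r<\pi$.

On $\Pi=\{\Re z\ge0\}$, the Wronskian identity shows that $dr$ is a constant multiple of $dz/(zK_\nu(z)^2)$. So $|dr|$ makes $\Pi$ a complete, simply connected flat surface with boundary. It has a corner of angle $(n-1)\pi$ at $0$, where $r=1$. The positive imaginary axis runs counterclockwise along $|r|=1$, with $\Pi$ on the outside, and the negative one is its mirror image. Thus the boundary is concave everywhere.

Every point is joined to the boundary by a shortest geodesic, which makes an angle of at least $\pi/2$ with both boundary directions. By the Gauss--Bonnet theorem, geodesics leaving the boundary in this way neither meet each other nor return to the boundary. Hence the quadrant $0\le\arg z\le\pi/2$ is foliated by the rays
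\[
r=\rho e^{\ii\vartheta}\quad(\rho\ge1,\ \vartheta>0),\qquad
r=1+\rho e^{\ii\vartheta}\quad(\rho>0,\ (1-\tfrac n2)\pi\le\vartheta\le0).
\]
Lift the first family to chart A and the second to chart B. This is a continuous lift of the quadrant. The lower quadrant is symmetric, with $E_{-1}$ in place of $E_1$, and the two lifts agree in chart B along the real axis. At $z=\pm\ii y$ both horizontal thimbles are stable, with the same phases by \eqref{eq:logr}. So the family descends to the $z^2$-plane.

Property (1) has been shown. Property (2) follows from \eqref{eq:logr} and uniqueness of lifts. Property (3) follows from the asymptotics at $0$ and $\infty$, and from the support property on compact sets of parameters.
\end{proof}

\subsection{}\label{sc:pair}
Suppose that $\cK$ has rank two and that $\phi$ is not the phase of a stable object. The heart $\cP(\phi,\phi+1]$ has finite length, with two simple objects $A$ and $A'$. By Lemma \ref{lm:models}, we may assume that $A$ is exceptional. Let $A''$ be the fiber of $A'\to\Hom^*(A',A)^\vee\otimes A$. Then $(A,A'')$ is an exceptional pair. Since $\Hom^{\le0}(A',A)=0$, its non-negative shifts generate $\cP(>\phi)$ under extensions. Up to shifts, only finitely many pairs occur.

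\section{Stability conditions for large superpotentials}\label{sc:gluing}

\subsection{}
Call $p\in P\setminus\Delta$ \emph{regular} if $W$ is Morse and its distinct critical values have distinct imaginary parts. Consider the ray $t\cdot p$ with $t\to+\infty$. Along it, non-zero morphisms between distinct horizontal thimbles go from much smaller to much larger geometric phases. So for $t\gg0$ there is a unique point of $\cX$ over $t\cdot p$ at which the horizontal thimbles are stable, with phases close to the geometric ones.

A family of points of $\cX$ is \emph{standard} if it has this form far out on every regular ray that it contains. We will construct standard families by gluing the local models. The following lemma is a form of the gluing of t-structures in \cite{BBD,Bez}.

\begin{lemma}\label{lm:exceptional}
Let $(E_1,\ldots,E_M)$ be a full exceptional collection in $\cD$. The objects $E_i[k]$ with $k\ge0$ generate under extensions the aisle of a bounded t-structure. Its heart has finite length, with simple objects $L_1,\ldots,L_M$ such that $L_i\cong E_i$ modulo $\langle E_1,\ldots,E_{i-1}\rangle$.

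As the $E_i$ are shifted arbitrarily, only finitely many $L_i$ occur up to shift, and the total length of the cohomology of any fixed object stays bounded.
\end{lemma}

\begin{proof}
Start with $X=E_i$. For $j=i-1,\ldots,1$ in turn, replace $X$ by the cone of
\[
\Hom^{\le0}(E_j,X)\otimes E_j\to X,
\]
and call the result $L_i$. Then $\Hom^{\le0}(E_j,L_i)$ is $\bfk$ in degree zero if $j=i$, and vanishes otherwise. Also, $L_i$ is an iterated extension of $E_i$ and objects $E_j[k]$ with $j<i$ and $k\ge1$. Hence the $L_i$ form a simple-minded collection, which generates the same aisle. The last assertions hold because a finite-dimensional graded vector space has only finitely many truncations.
\end{proof}

\subsection{}\label{sc:regimes}
We consider two kinds of limits, which we call \emph{regimes}. A statement holds \emph{eventually} if it holds on a neighborhood of the limit, and $o(\cdot)$ refers to this limit.

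\subsubsection{}
In regime I, we fix a good point $p_0$ and take $p=t\cdot p'$, where $p'\notin\Delta$, $p'\to p_0$ and $t\to+\infty$.

\subsubsection{}
In regime II, we fix $u_0\notin\Delta$ and general weighted homogeneous polynomials $v_j$ of degree $j$ for $0\le j<2d$. Set $v_{2d}=q$ and
\[
\ell=\sum_{j\le d}v_j,\qquad Q=\sum_{j\ge d}v_j.
\]
Then $\ell$ is Morse on $V_{u_0}$. The monomials $x_i^{d/d_i}$ and $x_i^{d/d_i}x_j$ span the $1$-jets at each non-zero point, so $Q$ is Morse on $V_0\setminus\{0\}$, with non-zero critical values. Set
\begin{equation}\label{eq:disk}
p(u,s,t)=(t\cdot u,W_{s,t}),\qquad
W_{s,t}=\sum_{j\ge d}s^{2d-j}v_j+s^d\sum_{j<d}t^{d-j}v_j .
\end{equation}
The regime is $u\to u_0$, $|st|\to\infty$ and $|t/s|\to0$, with $\arg s$ and $\arg t$ converging. On compact sets one has
\[
W_{s,t}(t\cdot y)=(st)^d\bigl(\ell(y)+o(1)\bigr),\qquad
W_{s,t}(s\cdot y)=s^{2d}\bigl(Q(y)+o(1)\bigr).
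\]
This produces \emph{inner} critical points from $\ell|_{V_{u_0}}$ and \emph{outer} ones from $Q|_{V_0\setminus\{0\}}$. Eventually there are no others. Indeed, after rescaling, any others would accumulate at a critical point of $v_d$ or $q$ on $V_0\setminus\{0\}$.

\subsection{}
In either regime, the critical points fall into \emph{clusters}, indexed by the critical points and nodes of the limits. Cluster $i$ has a large parameter $\Lambda_i$. It is $t^{2d}$ in regime I, and $|st|^d$ or $|s|^{2d}$ for inner or outer clusters. Rescaling the normal form gives
\[
W=c_i+W^{\mathrm{mod}},\qquad \Omega=e^{\kappa_i}g_i\,\Omega^{\mathrm{mod}},
\]
with model parameter $z_i=o(\Lambda_i)$. Measure radii in the model so that $W^{\mathrm{mod}}$ has weight one. Then the chart has radius comparable to $\Lambda_i$. The function $g_i$ is bounded on it, and tends to $1$ on radii $o(\Lambda_i)$. In regime I, $\kappa_i=O(\log t)$. In regime II, $\Im\kappa_i$ is bounded, and $|e^{\kappa_i}|$ is comparable to $|t|^a\Lambda_i^{-n/2}$ or $|s|^a\Lambda_i^{-n/2}$ for inner or outer clusters.

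Call two clusters \emph{coincident} if $\Lambda_i=\Lambda_j$ and $c_i-c_j=o(\Lambda_i)$. If they are not coincident, then the direction of $c_j-c_i$ converges, and
\begin{equation}\label{eq:separation}
1+|z_i|+|z_j|+|\kappa_i-\kappa_j|=o(|c_i-c_j|).
\end{equation}
A direction $\theta$ is \emph{generic} if it is not parallel to any of these limit directions. Continuing local thimbles in such a direction gives embeddings $\iota_i^\theta\colon\cK_i\to\cD$ of the model categories, which form a semiorthogonal decomposition. Coincident clusters have disjoint vanishing cycles, so they are mutually orthogonal. The vanishing cycles in the reference fiber only move by isotopy. Hence, with the trivializations of Section \ref{sc:models}, these categorical data are constant in the regime.

Fix a generic direction $\theta_0$ close to $0$.

\begin{lemma}\label{lm:laplace}
Uniformly for stable objects $A$ of the model $\cK_i$, one has
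\[
Z_p(\iota_i^{\theta_0}A)=e^{\kappa_i-c_i}Z^{\mathrm{mod}}(A)\,(1+o(1)).
\]
\end{lemma}

\begin{proof}
First consider the part of a thimble over $|w-c_i|\ge\eta\Lambda_i$, for a small fixed $\eta>0$. Rescale a point of the fiber over $w$ by the maximum of $|t|$ and its weighted norm, and rescale $W$ correspondingly. Since the ray is generic, every limit of such points is a regular point of the limit function. That function is the one given by $p_0$, or one of $\ell$, $v_d$, $Q$ and $q$. Hence $(w-c_i)\partial_w$ has a lift whose $C^1$-norm in the rescaled coordinates is uniformly bounded. The periods of $e^{-\kappa_i}\Omega/dW$ along the ray therefore have uniform polynomial growth. So this part of the integral is $e^{\kappa_i-c_i}O(e^{-\eta'\Lambda_i})$ for some $\eta'>0$, which is negligible by Lemma \ref{lm:models}(3).

It remains to replace $g_i$ by $1$ in the chart. We may assume that $z_i$ is bounded or tends to infinity. If it is bounded, use dominated convergence and Lemma \ref{lm:models}(3). The only exception is the vanishing sphere as $z_i\to0$, and there the model integrand has almost constant phase on the round sphere. If $z_i\to\infty$, use Laplace's method for the thimbles from $\pm z_i$. Their cone $S$ is stable only when $\Im z_i$ is bounded, in which case one of the two terms dominates.
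\end{proof}

\subsection{}
Fix generic directions $\theta_\pm$ close to $-\pi/2$, one on each side. Each orders the clusters from right to left. We order coincident clusters in opposite ways for the two signs. Let $\cD^\pm_{\le i}$ be the resulting filtrations of $\cD$.

Write $j\prec i$ if $j$ precedes $i$ in both orders. Then the two clusters are not coincident, and
\begin{equation}\label{eq:cone}
\Re(c_j-c_i)\ge\eta\,|c_j-c_i|
\end{equation}
for a fixed $\eta>0$. Set $\epsilon=1/(40M)$, where $M$ is the rank of $K(\cD)$.

\begin{proposition}\label{pr:gluing}
Each regime eventually lifts to a continuous standard family in $\cX$. At each point of it, there is $\phi\in[0,1]$ such that the heart $\cP(\phi,\phi+1]$ has the following properties.
\begin{enumerate}
\item For either sign, it is given by Lemma \ref{lm:exceptional}, applied to shifts of one of finitely many exceptional collections refining the decomposition by the $\iota_i^{\theta_\pm}\cK_i$. The shifts in cluster $i$ are $\pi^{-1}\Im(c_i-\kappa_i)+O(1+|z_i|)$.
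\item Each simple object belongs to a cluster. For either sign, $\cD^\pm_{\le i}$ is generated by the simple objects belonging to the clusters up to $i$.
\item A simple object $L$ of cluster $i$ has phase in $[\phi+\epsilon/2,\phi+1-\epsilon/2]$, and
\[
Z_p(L)=e^{\kappa_i-c_i}Z^{\mathrm{mod}}(A)\,(1+o(1))
\]
for a stable object $A$ of $\cK_i$. If $A$ is a shift of the vanishing sphere of a node, then so is $L$.
\end{enumerate}
\end{proposition}

\begin{proof}
Let $\cP_i$ be the slicing of Lemma \ref{lm:models} on $\cK_i$, with phases raised by $\pi^{-1}\Im(\kappa_i-c_i)$. Call $\phi$ \emph{admissible} if it is at distance more than $\epsilon$ from all phases of all the $\cP_i$. There are at most $4M$ such phases modulo $\bZ$, so admissible numbers exist. Admissibility is open in $p$, since it can be tested on the simple objects of the local hearts.

For admissible $\phi$, let $\cU_\phi^\theta$ be the extension closure of the subcategories $\iota_i^\theta\cP_i(>\phi)$. By Section \ref{sc:pair}, it is an aisle as in Lemma \ref{lm:exceptional}. Its generators in cluster $i$ are objects from a finite list, shifted by
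\[
k_i=\phi+\pi^{-1}\Im(c_i-\kappa_i)+O(1+|z_i|).
\]

\emph{Step 1: the aisles for $\theta_+$ and $\theta_-$ agree.} Let $A$ be in the finite list. By (F2), the objects $\iota_i^{\theta_+}A$ and $\iota_i^{\theta_-}A$ differ by a fixed object generated by the clusters $j$ in the downward sector at $c_i$. For these clusters, $\Im(c_i-c_j)$ is comparable to $|c_i-c_j|$. By \eqref{eq:separation}, $k_i-k_j\to+\infty$. So the difference, shifted by $k_i+O(1)$, eventually lies in both aisles. Each aisle thus contains the generators of the other. We write $\cU_\phi$ for the common aisle and $H_\phi$ for its heart.

\emph{Step 2: the simple objects.} Write $K(\cD)=\bigoplus_iK_i$, where $K_i$ is the image of $K(\cK_i)$ under $\iota_i^{\theta_0}$. By (F2), $K(\cD^\pm_{\le i})$ is the sum of the $K_j$ up to $i$ in the corresponding order. By Lemma \ref{lm:exceptional}, it is also spanned by a subset of the basis of simple objects.

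The simple objects lying in both $\cD^+_{\le i}$ and $\cD^-_{\le i}$ therefore span the intersection of these two groups, which contains $K_i$. So they include all the simple objects which first appear at step $i$ of either filtration. These have a non-zero component in $K_i$, and hence first appear at step $i$ of both. This proves (2). It also shows that such an object has class
\[
[L]=[\iota_i^{\theta_0}A]+\sum_{j\prec i}\gamma_j,
\]
where $A$ is simple in $\cP_i(\phi,\phi+1]$ and $\gamma_j\in K_j$ belongs to a fixed finite set.

Suppose that $A$ is a shift of the sphere of a node. It is disjoint from the thimbles of all other clusters. The procedure of Lemma \ref{lm:exceptional} then leaves it unchanged, and all $\gamma_j$ vanish. In every other case, the terms $Z_p(\gamma_j)$ are negligible, by Lemma \ref{lm:models}(3), Lemma \ref{lm:laplace}, \eqref{eq:separation} and \eqref{eq:cone}. This gives the formula in (3).

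\emph{Step 3: the stability condition.} By Step 2, $Z_p$ eventually sends the simple objects of $H_\phi$ into the sector in (3), for all admissible $\phi$. Since $H_\phi$ has finite length, this defines a stability condition with $\cP(\phi,\phi+1]=H_\phi$.

Let $\phi'\in(\phi,\phi+1)$ also be admissible. Then $\cU_\phi[1]\subset\cU_{\phi'}\subset\cU_\phi$, so $H_{\phi'}$ is a tilt of $H_\phi$. The central charges of non-zero torsion objects have phase greater than $\phi'$, and those of non-zero torsion-free objects have phase less than $\phi'$. Hence the torsion pair is the one given by Harder--Narasimhan filtrations. So the stability condition is independent of $\phi$, and it is continuous in $p$. The construction is intrinsic, so it does not depend on the trivializations at the nodes.

\emph{Step 4: the family is standard.} Go to infinity along a regular ray. In each cluster of rank two, $|\Im z_i|\to\infty$. By Lemma \ref{lm:models}(2), the local aisles are then generated by the local horizontal thimbles, shifted to have geometric phase in $(\phi,\phi+1)$.

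Now apply the argument of Step 1 to the individual critical values along the ray. It lets us turn the local thimbles to a direction next to $\theta_+$, and then turn all the thimbles of $W$ back to the horizontal, without changing the aisle. Indeed, every critical value crossed is lower than the starting point by an amount tending to infinity. So $H_\phi$ is generated by the shifted horizontal thimbles, as required.
\end{proof}

\section{Rational singularities}\label{sc:proof}

\begin{proposition}\label{pr:global}
There is a continuous standard section of $\cX$ over $P\setminus\Delta$. Moreover, there is $c>0$ such that, for all $p\notin\Delta$ near the origin,
\begin{equation}\label{eq:heavy0}
m_p(X)\ge c\qquad\text{for all }X\in\cD_p\text{ not in }\cF .
\end{equation}
\end{proposition}

\begin{proof}
Regular points are dense, and lifts along a ray are unique. So the families of regime I glue to a section over $O\setminus\Delta$, for an open set $O\subset P$. For every compact set of good points, $O$ contains its dilation by all sufficiently large $t$.

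By Lemma \ref{lm:good}, there is a weighted homogeneous system of parameters
\[
(\pi',\pi'')\colon P\to\bC^{\dim P-2}\times\bC^2
\]
such that $\pi''$ vanishes at all points which are not good. Set
\[
B=\{|\pi'|<1,\ |\pi''|<1\},\qquad K=B\cap\{|\pi''|>1/2\}.
\]
The closure of $K$ is a compact set of good points, and $B$ is a contractible Stein domain. The ring $\bC[P]$ is free over the subring generated by the parameters. So the classical Hartogs theorem shows that $B$ is the envelope of holomorphy of $K$.

For $t\gg0$, Proposition \ref{pr:hartogs} extends the section from $(t\cdot K)\setminus\Delta$ to $(t\cdot B)\setminus\Delta$. The extensions for nearby values of $t$ agree on an open set. They are therefore compatible, and define a section over $P\setminus\Delta$.

Any regular point can be joined to $K$ by a path of good points outside $\Delta$. After a large dilation, this path lies in $O$. Uniqueness of lifts along it shows that the section is standard.

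Let $\delta$ be $0$ on $\cF$ and $1$ on all other objects. This is a size, and it is invariant under parallel transport. Fix a large $t$, and apply Proposition \ref{pr:gluing}(3) and Lemma \ref{lm:models}(3) on $(t\cdot K)\setminus\Delta$. The simple objects lie in a sector of angle at most $(1-\epsilon)\pi$. Their masses are bounded below, except for the spheres of nodes, which belong to $\cF$. A stable object outside $\cF$ has a composition factor outside $\cF$, so $g_\delta$ is bounded above on $(t\cdot K)\setminus\Delta$. Proposition \ref{pr:hartogs} gives \eqref{eq:heavy0} on $(t\cdot B)\setminus\Delta$.
\end{proof}

For $u\notin\Delta$ and $t>0$, let $\sigma_{u,t}$ be the value of this section at $(t\cdot u,q)$, with central charge multiplied by $t^{-a}$. By \eqref{eq:scaling}, it is a stability condition on a category $\cD\supset\cF(V_u)$ independent of $t$, with central charge
\[
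Z_{u,t}=\int e^{-t^{2d}q}\,\Omega_u .
\]
On $H_n(V_u;\bZ)$, this is holomorphic in $(u,t)$ also at $t=0$, where it equals $Z_u$.

\begin{proposition}\label{pr:estimates}
Assume $a>0$, and let $u_0\in U\setminus\Delta$. There are a neighborhood of $u_0$ and constants $t_0,c,C>0$ such that the following hold for $\sigma_{u,t}$, for all $u$ in this neighborhood and $0<t\le t_0$.
\begin{enumerate}
\item If $X\notin\cF$, then $m(X)\ge ct^{-a}$.
\item For each non-zero $E\in\cF$, the numbers $m(E)$ and $|\phi^\pm(E)|$ are bounded independently of $u$ and $t$.
\item One has $\dim\Hom^*(G,X)\le Cm(X)$ for all $X\in\cD$.
\item If $X\in\cF$ is stable, then $\|X\|\le C|Z_{u,t}(X)|$.
\end{enumerate}
\end{proposition}

Statement (3) is a uniform mass-Hom bound in the sense of \cite{HR}.

\begin{proof}
Statement (1) is \eqref{eq:heavy0}.

For (2) and (3), we use the family \eqref{eq:disk}. For $R$ large and $u$ near $u_0$, the set $\{|st|\ge R,\ |t/s|\le1/R\}$ is covered by finitely many families of regime II. These are standard, so they agree with the section of Proposition \ref{pr:global}. For small $t>0$, consider the disk
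\[
s\mapsto p(u,s,t),\qquad |s|\le R/t .
\]
It avoids $\Delta$, and its center is $(t\cdot u,q)$. By Lemma \ref{lm:psh}, it suffices to prove (2) and (3) on its boundary, with masses multiplied by $t^{-a}$.

On the boundary, the inner parameter is the constant $R^d$. By Proposition \ref{pr:gluing}, the inner generators of the aisle have bounded shifts, and the inner simple objects have masses bounded above and below. The inner clusters are consecutive in both orders. By \eqref{eq:separation} and \eqref{eq:cone}, an outer simple object has mass bounded above if it precedes them in both orders, and mass bounded below if it follows them in both.

The image of a closed Lagrangian under $W_{s,t}$ has size $O(|st|^d)$, so it eventually misses the rays from the outer clusters. Since the categorical data are constant, $\cF$ is orthogonal to the outer thimbles in directions $\theta_\pm$ throughout the regime. Hence every $E\in\cF$ lies in the inner part of both semiorthogonal decompositions.

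It follows that $E[N]$ lies in the aisle and $E[-N]$ lies in its right orthogonal, for some $N$ depending only on $E$. This bounds $\phi^\pm(E)$. By Lemma \ref{lm:exceptional}, the cohomology of $E$ has bounded length. By Proposition \ref{pr:gluing}(2), each of its composition factors is inner, or precedes the inner clusters in both orders. This bounds $m(E)$ and proves (2).

The simple objects lie in a sector of angle at most $(1-\epsilon)\pi$, so it is enough to prove (3) for simple $X$. There are finitely many of these up to shift, so $\dim\Hom^*(G,X)$ is bounded. If $X$ precedes the inner clusters in one of the orders, then it is generated by outer thimbles, and $\Hom^*(G,X)=0$. Otherwise its mass is bounded below. This proves (3).

For (4), shift $X$ to have phase in $(0,1]$. By (2) for $G$ and by (F3), the space $\Hom^*(X,G)$ lies in a fixed range of degrees. Apply Lemma \ref{lm:amplitude} to the members $T$ of a full exceptional collection. Together with (3), it bounds each $|\chi(X,T)|$ by a fixed multiple of $m(X)$. These Euler characteristics are coordinates on $K(\cD)$.
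\end{proof}

\begin{proof}[Proof of Theorem \ref{th:main}]
Fix $u$. Let $\cP_u(\phi)$ consist of zero and the objects $E\in\cF(V_u)$ such that both $\phi^\pm_{u,t}(E)$ converge to $\phi$ as $t\to0$. These subcategories are compatible with the shift, and $\Hom(\cP_u(\phi),\cP_u(\phi'))=0$ for $\phi>\phi'$.

\emph{Harder--Narasimhan filtrations.} Fix a non-zero $E\in\cF$, and let $m_0$ bound its mass for $t\le t_0$. Let $\Gamma\subset H_n(V_u;\bZ)$ be the finite set of classes of norm at most $C(m_0+1)$. Choose $t_1\le t_0$ so that:
\begin{itemize}
\item $ct_1^{-a}>m_0+1$, which is possible because $a>0$;
\item for $\gamma\in\Gamma$, the number $Z_{u,t}(\gamma)$ varies by at most $1$ on $[0,t_1]$;
\item for $\gamma,\gamma'\in\Gamma$, the real analytic function $\Im\bigl(Z_{u,t}(\gamma)\overline{Z_{u,t}(\gamma')}\bigr)$ is either identically zero or nowhere zero on $(0,t_1]$.
\end{itemize}
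By Proposition \ref{pr:estimates}(1) and (4), for $t\le t_1$ every stable object of mass at most $m_0+1$ lies in $\cF$ and has class in $\Gamma$.

Let $A$ be a stable factor of $E$ at $t_1$. We claim that $A$ is stable for all $t\in(0,t_1]$. Otherwise there is a largest $t_2<t_1$ at which it is not, and $A$ is strictly semistable there. Its stable factors at $t_2$ have mass at most $m_0+1$, so their classes lie in $\Gamma$. Their central charges are aligned at $t_2$, hence for all nearby $t$, and they remain stable nearby. So $A$ is strictly semistable for $t$ slightly larger than $t_2$, a contradiction.

By (4), $|Z_{u,t}(A)|\ge\|A\|/C>0$ on $(0,t_1]$. Hence $|Z_u(A)|\ge\|A\|/C$, and the phase of $A$ converges. The order of the phases of the stable factors does not change on $(0,t_1]$. Grouping the factors by their limit phases gives a Harder--Narasimhan filtration of $E$ in $\cF$ with respect to $\cP_u$.

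\emph{Central charge and support.} If $E\in\cP_u(\phi)$, then all its stable factors have limit phase $\phi$. Summing over them gives $Z_u(E)\in\bR_{>0}e^{\pi\ii\phi}$ and $\|E\|\le C|Z_u(E)|$. Thus $\sigma_u=(Z_u,\cP_u)$ is a stability condition with the support property.

\emph{Continuity.} Let $u$ vary in a small ball on which Proposition \ref{pr:estimates} holds, and fix $E\in\cF$. For sufficiently small $t$, statements (1) and (2) show that the stable factors $A$ of $E$ lie in $\cF$ at every point of the ball. By (4), at that point $\partial_u\log Z_{u,t}(A)$ is bounded by a constant independent of $A$, $E$ and $t$. Nearby, $\phi^+_{u,t}(E)$ lies between the phase of the first stable factor and the largest phase of a stable factor. The analogous statement holds for $\phi^-_{u,t}(E)$.

Hence $\phi^\pm_{u,t}(E)$ are Lipschitz in $u$, with a constant independent of $E$ and $t$. The same is then true of their limits as $t\to0$, so $\sigma_u$ is continuous in $u$. It is defined from a single section over $P\setminus\Delta$, so the induced map on the universal cover of $U\setminus\Delta$ is equivariant. This map is holomorphic because $Z_u$ is.
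\end{proof}

\begin{thebibliography}{HKKP}

\bibitem[AGH]{AGH} B.~Antieau, D.~Gepner and J.~Heller, \emph{K-theoretic obstructions to bounded t-structures}, Invent. Math. 216 (2019).

\bibitem[ALT]{ALT} A.~Aravena, P.~Liu and J.~Tevelev, \emph{Gepner stability conditions on hypersurface categories}, arXiv:2611.05350.

\bibitem[Bay]{Bay} A.~Bayer, \emph{A short proof of the deformation property of Bridgeland stability conditions}, Math. Ann. 375 (2019).

\bibitem[BBD]{BBD} A.~Beilinson, J.~Bernstein and P.~Deligne, \emph{Faisceaux pervers}, Ast\'erisque 100 (1982).

\bibitem[Bez]{Bez} R.~Bezrukavnikov, \emph{Quasi-exceptional sets and equivariant coherent sheaves on the nilpotent cone}, Represent. Theory 7 (2003).

\bibitem[Bri07]{Bri07} T.~Bridgeland, \emph{Stability conditions on triangulated categories}, Ann. of Math. 166 (2007).

\bibitem[Bri09]{Bri09} T.~Bridgeland, \emph{Stability conditions and Kleinian singularities}, Int. Math. Res. Not. (2009).

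\bibitem[BQS]{BQS} T.~Bridgeland, Y.~Qiu and T.~Sutherland, \emph{Stability conditions and the $A_2$ quiver}, Adv. Math. 365 (2020).

\bibitem[BS]{BS} T.~Bridgeland and I.~Smith, \emph{Quadratic differentials as stability conditions}, Publ. Math. IH\'ES 121 (2015).

\bibitem[BPPW]{BPPW} N.~Broomhead, D.~Pauksztello, D.~Ploog and J.~Woolf, \emph{Partial compactification of stability manifolds via massless semistable objects}, arXiv:2208.03173.

\bibitem[Dlo]{Dlo} G.~Dloussky, \emph{Enveloppes d'holomorphie et prolongements d'hypersurfaces}, S\'eminaire Pierre Lelong 1975/76, Lecture Notes in Math. 578, Springer, 1977.

\bibitem[DG]{DG} F.~Docquier and H.~Grauert, \emph{Levisches Problem und Rungescher Satz f\"ur Teilgebiete Steinscher Mannigfaltigkeiten}, Math. Ann. 140 (1960).

\bibitem[Fan]{Fan} Y.-W.~Fan, \emph{Special Lagrangians and Bridgeland stable objects beyond geometric stability conditions: the product case}, arXiv:2602.03041.

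\bibitem[Fle]{Fle} H.~Flenner, \emph{Divisorenklassengruppen quasihomogener Singularit\"aten}, J. Reine Angew. Math. 328 (1981).

\bibitem[GPS]{GPS} S.~Ganatra, J.~Pardon and V.~Shende, \emph{Sectorial descent for wrapped Fukaya categories}, J. Amer. Math. Soc. 37 (2024).

\bibitem[GR]{GR} H.~Grauert and R.~Remmert, \emph{Konvexit\"at in der komplexen Analysis}, Comment. Math. Helv. 31 (1956).

\bibitem[GVW]{GVW} S.~Gukov, C.~Vafa and E.~Witten, \emph{CFT's from Calabi--Yau four-folds}, Nuclear Phys. B 584 (2000).

\bibitem[HKK]{HKK} F.~Haiden, L.~Katzarkov and M.~Kontsevich, \emph{Flat surfaces and stability structures}, Publ. Math. IH\'ES 126 (2017).

\bibitem[HKKP]{HKKP} F.~Haiden, L.~Katzarkov, M.~Kontsevich and P.~Pandit, \emph{Towards categorical K\"ahler geometry}, arXiv:2609.00978.

\bibitem[HL]{HL} D.~Halpern-Leistner, \emph{The noncommutative minimal model program}, arXiv:2301.13168.

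\bibitem[HJR]{HJR} D.~Halpern-Leistner, J.~Jiang and A.-A.~Robotis, \emph{Quasi-convergence of stability conditions}, arXiv:2401.00600.

\bibitem[HR]{HR} D.~Halpern-Leistner and A.-A.~Robotis, \emph{The space of augmented stability conditions}, arXiv:2501.00710.

\bibitem[Ike]{Ike} A.~Ikeda, \emph{Stability conditions on $\mathrm{CY}_N$ categories associated to $A_n$-quivers and period maps}, Math. Ann. 367 (2017).

\bibitem[IQ]{IQ} A.~Ikeda and Y.~Qiu, \emph{$q$-Stability conditions on Calabi--Yau-$\mathbb{X}$ categories}, Compos. Math. 159 (2023).

\bibitem[Joy]{Joy} D.~Joyce, \emph{Conjectures on Bridgeland stability for Fukaya categories of Calabi--Yau manifolds, special Lagrangians, and Lagrangian mean curvature flow}, EMS Surv. Math. Sci. 2 (2015).

\bibitem[KRZ]{KRZ} T.~Karube, A.-A.~Robotis and V.~Zuliani, \emph{Toward the noncommutative minimal model program for Fano varieties}, arXiv:2601.20739.

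\bibitem[LC]{LC} J.~Le and X.-W.~Chen, \emph{Karoubianness of a triangulated category}, J. Algebra 310 (2007).

\bibitem[LU22]{LU22} Y.~Lekili and K.~Ueda, \emph{Homological mirror symmetry for Milnor fibers via moduli of $A_\infty$-structures}, J. Topol. 15 (2022).

\bibitem[LU24]{LU} Y.~Lekili and K.~Ueda, \emph{Rabinowitz Fukaya categories as cluster categories}, arXiv preprint, 2024.

\bibitem[Mac]{Mac} E.~Macr\`i, \emph{Stability conditions on curves}, Math. Res. Lett. 14 (2007).

\bibitem[Nee]{Nee} A.~Neeman, \emph{Bounded t-structures on the category of perfect complexes}, Acta Math. 233 (2024).

\bibitem[Sei00]{Sei00} P.~Seidel, \emph{Graded Lagrangian submanifolds}, Bull. Soc. Math. France 128 (2000).

\bibitem[Sei08]{Sei08} P.~Seidel, \emph{Fukaya categories and Picard--Lefschetz theory}, European Mathematical Society, 2008.

\bibitem[Sei09]{Sei09} P.~Seidel, \emph{Symplectic homology as Hochschild homology}, Algebraic geometry (Seattle 2005), Proc. Sympos. Pure Math. 80, 2009.

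\bibitem[SV]{SV} A.~Shapere and C.~Vafa, \emph{BPS structure of Argyres--Douglas superconformal theories}, arXiv:hep-th/9910182.

\bibitem[Smi]{Smi} I.~Smith, \emph{Quiver algebras as Fukaya categories}, Geom. Topol. 19 (2015).

\bibitem[Tho06]{Tho} R.~P.~Thomas, \emph{Stability conditions and the braid group}, Comm. Anal. Geom. 14 (2006).

\bibitem[Tho97]{Thm} R.~W.~Thomason, \emph{The classification of triangulated subcategories}, Compos. Math. 105 (1997).

\bibitem[Wat]{Wat} G.~N.~Watson, \emph{A treatise on the theory of Bessel functions}, second edition, Cambridge University Press, 1944.

\end{thebibliography}

\end{document}
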